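\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,enumerate}
\usepackage[margin=1.2in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newcommand{\eps}{\varepsilon}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ex}{\mathrm{ex}}

\title{Decomposing digraphs into arbitrarily oriented Hamilton cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $n$ be large and let $G$ be a $d$-regular robust outexpander on $n$ vertices, where $d$ is linear in $n$. We show that $G$ can be decomposed into copies of any given orientation $C$ of the $n$-cycle, unless $d$ is odd and fewer than $n/d$ vertices of $C$ are neither sources nor sinks. In that case no decomposition exists. This extends the Hamilton decomposition theorem of K\"uhn and Osthus from the consistent orientation to all orientations. In particular, Kelly's conjecture on regular tournaments holds for large $n$ and every orientation, with exactly one exception when $n\equiv 3\pmod 4$.
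\end{abstract}

\maketitle

\section{Introduction}

By a theorem of Ghouila-Houri \cite{GH}, minimum semidegree $n/2$ forces a consistently oriented Hamilton cycle in a digraph on $n$ vertices. Two lines of research ask for more than this: one asks for other orientations, the other for many edge-disjoint cycles.

The first line is now well understood. Thomason \cite{Tho} found every orientation of a Hamilton cycle in every large strongly connected tournament. Following H\"aggkvist and Thomason \cite{HT} and DeBiasio and Molla \cite{DM}, it was shown by DeBiasio, K\"uhn, Molla, Osthus and Taylor \cite{DKMOT} that for large $n$ the bound $n/2$ forces all orientations but the antidirected one. Related thresholds appear in \cite{DT,Kel,WWZ}. The proof in \cite{DKMOT} rests on the theorem of Taylor \cite{Tay} that a robust outexpander of linear semidegree contains every orientation of a Hamilton cycle. (Robust outexpanders, introduced in \cite{KOT}, are defined in Section~\ref{sec:tools}. A recent proof of Taylor's theorem is due to DeBiasio \cite{DeB}.)

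The central problem of the second line was Kelly's conjecture from 1968 that every regular tournament has a Hamilton decomposition. K\"uhn and Osthus proved it for large tournaments in the following general form. Here a digraph is \emph{$d$-regular} if all its in- and outdegrees equal $d$.

\begin{theorem}[K\"uhn \& Osthus, \cite{KO}]\label{thm:KO}
For every $\alpha>0$ there is $\tau>0$ such that for every $\nu>0$ and all large $n$ the following holds. Every $d$-regular robust $(\nu,\tau)$-outexpander on $n$ vertices with $d\ge\alpha n$ has a decomposition into consistently oriented Hamilton cycles.
\end{theorem}

Much less is known where the two lines meet. Ferber and Long \cite{FL} obtained approximate decompositions of random digraphs into arbitrarily oriented Hamilton cycles. The exact decompositions of quasirandom digraphs found by Keevash and Staden \cite{KS} allow any cycle lengths, but the cycles are consistently oriented.

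For other orientations there is a parity obstruction. Call a vertex of an oriented cycle $C$ a \emph{transit vertex} if it is neither a source nor a sink, and let $t(C)$ be the number of these. Suppose that a $d$-regular digraph on $n$ vertices is decomposed into $d$ copies of an oriented $n$-cycle $C$. Each vertex is a source as often as it is a sink. So if $d$ is odd, each vertex is a transit vertex at least once, and hence $t(C)d\ge n$. Our main result says that there is no other obstruction.

\begin{theorem}\label{thm:main}
For all $0<\nu\le\tau\le\alpha/3\le1/3$ there is $n_0$ such that the following holds. Let $G$ be a $d$-regular robust $(\nu,\tau)$-outexpander on $n\ge n_0$ vertices with $d\ge\alpha n$, and let $C$ be any orientation of a cycle on $n$ vertices. Then $G$ has a decomposition into copies of $C$ if and only if $d$ is even or $t(C)d\ge n$.
\end{theorem}

Large digraphs of semidegree at least $(1/2+\eps)n$ and large oriented graphs of semidegree at least $(3/8+\eps)n$ are robust outexpanders \cite[Section 13]{KO}. Since $t(C)\equiv n\pmod 2$, we obtain the following.

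\begin{cor}
Let $\eps>0$, let $n$ be sufficiently large and let $C$ be an orientation of a cycle on $n$ vertices. A $d$-regular digraph $G$ on $n$ vertices has a decomposition into copies of $C$ in each of the following cases:
\begin{enumerate}[\rm(i)]
\item $G$ is a tournament, unless $n\equiv3\pmod 4$ and $t(C)=1$;
\item $G$ is an oriented graph and $d\ge(3/8+\eps)n$, unless $d$ is odd and $t(C)\le2$;
\item $d\ge(1/2+\eps)n$, unless $d$ is odd and $t(C)\le1$.
\end{enumerate}
In the excluded cases there is no such decomposition.
\end{cor}

Thus a regular digraph whose degree is slightly above the threshold of \cite{DKMOT} splits entirely into copies of $C$ whenever parity permits. Our proof uses neither Theorem~\ref{thm:KO}, nor Taylor's theorem, nor the regularity lemma. Its only deep ingredient is a theorem of Ehard, Glock and Joos \cite{EGJ} on matchings in hypergraphs. So it also gives a new proof of Kelly's conjecture for large tournaments.

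\section{Proof sketch}

We first embed all $d$ copies of $C$ except for some edges, which we call \emph{holes}. The holes lie in a small number of copies, the \emph{leaders}. We arrange that the unused edges of $G$ split into regular bipartite digraphs. K\"onig's theorem then gives each leader a perfect matching from the tails of its holes to their heads.

We have no control over these matchings. Inserting one of them rearranges the pieces of its leader, and in general this destroys the orientation pattern. We undo the rearrangement with a permutation network. The network runs along subpaths of $C$, called \emph{wires}, which must all be oriented in the same way. For a typical $C$ there are enough such wires only if their length is a small multiple of $\log n$. So we use switches which permute $q$ wires at once, for a large constant $q$. A switch is a complete bipartite digraph, and the leader uses only a perfect matching in it. The other edges are taken by $q$ \emph{helper} copies. Their wires get permuted too, but a second switch, shared by the helpers alone, restores them.

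To embed everything apart from the holes we prove a packing lemma. It cuts the cycles into short \emph{slots}, fills most slots using a hypergraph matching and fills the others by local exchanges. The lemma keeps exact control of the number of times each vertex is a source minus the number of times it is a sink. If $C$ has very few sinks, or very few transit vertices, then these must be placed in advance. This is where the parity condition is used.

Setting aside a structure which can absorb an arbitrary sparse leftover is the strategy of \cite{KO}, where switches are also used to exchange edges between cycles. Sorting networks were used to route paths by K\"uhn, Lapinskas, Osthus and Patel \cite{KLOP}; see also \cite{HMMP}. Random walks were used to distribute an oriented cycle in \cite{Kel}.

Sections~\ref{sec:notation} and~\ref{sec:tools} contain notation and tools. The packing lemma is proved in Section~\ref{sec:pack}, and Section~\ref{sec:rare} deals with cycles having few sinks or few transit vertices. In Section~\ref{sec:reserve} we show how to split the unused edges. In Section~\ref{sec:main} we build the networks and prove Theorem~\ref{thm:main}.

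\section{Notation}\label{sec:notation}

Our digraphs have a common vertex set $V$ of size $n$. They have no loops and at most one edge $xy$ from $x$ to $y$. The \emph{type} of an oriented path $w_0\dots w_j$ is the sequence of the directions of its $j$ edges. Given a type $Q$, a \emph{$Q$-walk} is a sequence of vertices joined by edges with these directions. It is a \emph{$Q$-path} if its vertices are distinct.

The cycles that we embed have vertex set $\Z_n$, and their vertices are called \emph{positions}. The \emph{role} of a position is $1$ for a source, $-1$ for a sink and $0$ for a transit position. A \emph{placement} is a bijection $\phi:\Z_n\to V$. Under $\phi$, the vertex $\phi(p)$ has the role of $p$. Given placements of $M$ cycles, the \emph{excess} $\ex(v)$ is the sum of the $M$ roles of $v$. Note that $\sum_v\ex(v)=0$ and that
\begin{equation}\label{eq:excess}
v\text{ is the tail of }M+\ex(v)\text{ and the head of }M-\ex(v)\text{ of the placed edges.}
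\end{equation}

A \emph{partial placement} is an injection $\psi:Z\to V$ with $Z\subseteq\Z_n$. The positions in $Z$, and the edges with both ends in $Z$, are \emph{frozen}. The set $Z$ is \emph{$k$-spaced} if every maximal run of positions outside $Z$ has at least $k$ elements. A \emph{packing} of partial placements $\psi_1,\dots,\psi_M$ in a digraph $H$ is a family of placements which extend them and map all non-frozen edges to distinct edges of $H$.

Put $\cR_0:=\{0\}$, $\cR_1:=\{-1,0,1\}$ and $\cR_2:=\{-1,1\}$. If all positions with a role outside $\cR_g$ are frozen, then all families of extensions have the same excess modulo $g$. Here congruence modulo $0$ means equality.

Constants in a hierarchy $a\ll b$ are chosen from right to left. The constants implicit in $O$, $\Omega$ and $\Theta$ depend only on the parameters $\eta$ and $k$ introduced below. An event is \emph{very likely} if it fails with probability $n^{-\omega(1)}$, so polynomially many such events are very likely to hold together.

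\section{Tools}\label{sec:tools}

\subsection{Robust expanders}

A digraph is a \emph{robust $(\nu,\tau)$-outexpander} if, for every $X\subseteq V$ with $\tau n<|X|<(1-\tau)n$, at least $|X|+\nu n$ vertices have at least $\nu n$ inneighbours in $X$. We need only one consequence of this. For $k\ge2$, call a digraph \emph{$(\eta,k)$-connected} if for all $x,y\in V$, possibly equal, and every type $Q$ of length $k$, there are at least $\eta n^{k-1}$ $Q$-walks from $x$ to $y$.

Such a digraph has minimum semidegree at least $\eta n$. So for each type $Q$ of bounded length $j\ge k$, any two distinct vertices are joined by $\Omega(n^{j-1})$ $Q$-paths. If we delete $o(n)$ vertices and a subdigraph of maximum degree $o(n)$, what remains is $(\eta/2,k)$-connected. We use these facts without further mention.

\begin{prop}\label{prop:conn}
Let $0<\nu\le\tau\le\alpha/3\le1/3$. There are $\eta>0$ and $k$ such that every large robust $(\nu,\tau)$-outexpander of minimum semidegree at least $\alpha n$ is $(\eta,k)$-connected.
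\end{prop}

\begin{proof}
Let $\nu':=\nu^2/4$ and $\alpha n\le|X|\le(1-2\tau)n$. We claim that at least $|X|+\nu'n$ vertices have at least $\nu'n$ outneighbours in $X$. Otherwise there is a set $Y$ of $\lceil n-|X|-\nu'n\rceil$ vertices sending fewer than $\nu'n^2$ edges to $X$. Then fewer than $n-|X|+\nu n/4<|Y|+\nu n$ vertices have $\nu n$ inneighbours in $Y$, a contradiction. The claim holds for inneighbours by definition. If $|X|>(1-2\tau)n$, then every vertex has at least $\nu'n$ in- and outneighbours in $X$.

Let $k:=\lceil1/\nu'\rceil+2$, and fix $x$ and $Q$. Let $X_j$ be the set of vertices reached from $x$ by at least $(\nu'n)^{j-1}$ walks which follow the first $j$ directions of $Q$. Then $|X_1|\ge\alpha n$ and $|X_{j+1}|\ge\min\{n,|X_j|+\nu'n\}$. Hence $X_k=V$.
\end{proof}

\subsection{Concentration and matchings}

Besides Chernoff's bound, we use two forms of the bounded differences inequality (see \cite{McD}).
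\begin{enumerate}[(B1)]
\item If $X$ is a function of independent variables, the $i$th of which can change $X$ by at most $c_i$, then very likely $|X-\mathbb EX|\le n^{0.05}(\sum c_i^2)^{1/2}$.
\item If $X$ is a function of boundedly many independent uniformly random bijections between sets of size at most $n$, and exchanging two values changes $X$ by at most $c$, then very likely $|X-\mathbb EX|\le cn^{0.55}$.
\end{enumerate}
Fix a family of paths of bounded length $j$ between two given vertices. An edge lies on $O(n^{j-2})$ of them, and on $O(n^{j-3})$ if it avoids both vertices. So (B1) gives the following.
\begin{enumerate}[(B1)]\setcounter{enumi}{2}
\item If the edges receive independent random labels, then the number of paths in the family with a prescribed sequence of labels is very likely within $n^{j-1.4}$ of its mean.
\end{enumerate}

The next result is the case of \cite[Theorem 1.2]{EGJ} with $\delta=1/2$ and weights in $\{0,1\}$.

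\begin{theorem}[Ehard, Glock \& Joos, \cite{EGJ}]\label{thm:EGJ}
Let $r\ge2$, let $\eps:=1/(100r^2)$ and let $\Delta$ be sufficiently large. Let $\cH$ be an $r$-uniform hypergraph with maximum degree at most $\Delta$, maximum codegree at most $\Delta^{1/2}$ and at most $\exp(\Delta^{\eps^2})$ hyperedges. Given at most $\exp(\Delta^{\eps^2})$ sets $T$ of hyperedges, each of size at least $\Delta^{3/2}$, there is a matching which contains $(1\pm\Delta^{-\eps})|T|/\Delta$ members of each $T$.
\end{theorem}

If the hyperedges have non-negative weights, the \emph{load} of a vertex or of a pair of vertices is the total weight of the hyperedges containing it.

\begin{prop}\label{prop:match}
Let $1/n\ll1/r,1/B$ with $r\ge2$, and put $\eps_0:=1/(500r^2)$. Let $\cH$ be an $r$-uniform hypergraph on at most $n^B$ vertices. Let $\omega$ be a weighting in which vertices have load at most $1$ and pairs have load at most $n^{-1/2}$. Given at most $n^B$ sets $T$ of hyperedges, there is a matching which contains at least $(1-n^{-\eps_0})\omega(T)-n^{1/2}$ members of each $T$.
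\end{prop}

\begin{proof}
Keep each hyperedge $e$ independently with probability $n^{1/4}\omega(e)$. Very likely all degrees are at most $\Delta:=n^{1/4}+n^{1/5}$, all codegrees are at most $n^{1/10}$, and each $T$ with $\omega(T)\ge n^{1/2}$ keeps $(1\pm n^{-1/4})n^{1/4}\omega(T)$ members. Now apply Theorem~\ref{thm:EGJ}.
\end{proof}

\subsection{Random paths with independent ends}

The ends of a long random walk are almost independent. A small correction makes them exactly independent without changing how often each edge is used.

\begin{prop}\label{prop:mu}
For all $\eta$ and $k$ there is an even $\ell\ge2k+8$ such that the following holds whenever $1/n\ll\theta\le1/4$. Let $H$ be $(\eta,k)$-connected with all in- and outdegrees $d\pm2n^{1-\theta}$, and let $Q$ be a type of length $\ell$. Then there is a probability distribution $\mu_Q$ on sequences $w=(w_0,\dots,w_\ell)\in V^{\ell+1}$ such that:
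\begin{enumerate}[\rm(i)]
\item each $w_j$ is uniform on $V$, and $(w_0,w_\ell)$ is uniform on $V^2$;
\item each pair $(w_{j-1},w_j)$ takes any given value with probability at most $(1+O(n^{-\theta}))/(dn)$;
\item $\mu_Q(w)=\Theta(n^{-\ell-1})$ if $w$ is a $Q$-walk in $H$, and $\mu_Q(w)=O(n^{-\ell-1-\theta})$ otherwise.
\end{enumerate}
\end{prop}

\begin{proof}
Multiply the adjacency matrix of $H$ by $(1-\Theta(n^{-\theta}))/d$, so that every row and column sum falls short of $1$ by $\Theta(n^{-\theta})$. Adding a non-negative matrix of rank one with entries $O(n^{-1-\theta})$ gives a doubly stochastic matrix $P$. Let $P_j$ be $P$ or $P^T$ according to the $j$th direction of $Q$.

Let $J$ be the matrix with all entries $1/n$. Any product of $k$ factors $P$ or $P^T$ has entries at least $\eta/(2n)$. So it has the form $(\eta/2)J+(1-\eta/2)K$ with $K$ doubly stochastic. As $P$ has entries $O(1/n)$, a product of more than $sk$ factors has entries $(1\pm O((1-\eta/2)^s))/n$. Thus for large $\ell=2m$ the matrices
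\[A:=nP_1\cdots P_m,\qquad B:=nP_{m+1}\cdots P_\ell,\qquad nP_1\cdots P_\ell\]
have all entries in $[0.9,1.1]$. Write the entries of the last one as $1+h(x,y)$. All row and column sums of $h$ vanish. Define
\[\mu_Q(w):=\frac1n\prod_{j=1}^\ell P_j(w_{j-1},w_j)\cdot\left(1-\frac{h(w_0,w_\ell)}{A(w_0,w_m)B(w_m,w_\ell)}\right).\]
The last factor lies in $[0.8,1.2]$, which gives (iii). The term involving $h$ vanishes when summed over $w_{m+1},\dots,w_\ell$ or over $w_0,\dots,w_{m-1}$. So $(w_{j-1},w_j)$ has distribution $P_j/n$, which gives (ii) and the first part of (i). Finally, $(w_0,w_\ell)=(x,y)$ has probability $n^{-3}\sum_z(A(x,z)B(z,y)-h(x,y))=n^{-2}$.
\end{proof}

\section{Packing cycles with control of the roles}\label{sec:pack}

This section is devoted to the packing lemma. Part (i) will embed most of our decomposition. Part (ii) is needed only in Section~\ref{sec:rare}.

\begin{lemma}\label{lem:pack}
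Suppose that $1/n\ll\kappa\ll\theta,\eta,1/k$ and $\theta\le1/4$. Let $H$ be an $(\eta,k)$-connected digraph with all in- and outdegrees $d\pm n^{1-\theta}$. Let $g\in\{0,1,2\}$, and let $C_1,\dots,C_M$ be oriented cycles on $\Z_n$, each with at least $n^{1-\kappa}$ positions of every role in $\cR_g$.
\begin{enumerate}[\rm(i)]
\item Suppose that $n^{2/3}\le M\le d-n^{1-\kappa}$. For each $i$ let $\psi_i$ be a partial placement of $C_i$ whose domain $Z_i$ is $k$-spaced, has size at most $n^{1-\theta}$ and contains all positions with a role outside $\cR_g$. Suppose that no vertex lies in more than $n^{-\theta}M$ of the sets $\psi_i(Z_i)$. Let $b:V\to\Z$ have sum zero, satisfy $|b|\le n^{-\theta}M$ and be congruent modulo $g$ to the excess of a family of extensions of the $\psi_i$. Then $\psi_1,\dots,\psi_M$ have a packing in $H$ with excess $b$.
\item Suppose that $g=1$ and $M\le n^{1-\theta}$, and let $\pi_1,\dots,\pi_M$ be any placements. Then there are a permutation $\sigma$ of $V$ and edge-disjoint copies of $C_1,\dots,C_M$ in $H$ such that each vertex has the same role in the $i$th copy as under $\sigma\circ\pi_i$.
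\end{enumerate}
\end{lemma}

We prove the two parts together, with $Z_i:=\emptyset$ in (ii). Let $\ell$ be given by Proposition~\ref{prop:mu} for $\eta/2$ and $k$.

Put each edge of $H$ into $H''$ independently with probability $n^{-\kappa}/2$, and let $H':=H-H''$. By (B1) and (B3) we can fix an outcome with the following properties. The digraph $H'$ is $(\eta/2,k)$-connected and has all in- and outdegrees $d'\pm2n^{1-\theta}$, where $d':=(1-n^{-\kappa}/2)d\ge M$. Moreover:
\begin{enumerate}[(H)]
\item[(H)] Given distinct vertices $x,y$, a type $Q$ of length $j\in[k,4\ell]$ and a choice of $H'$ or $H''$ for each of its edges, there are at least $n^{j-1-O(\kappa)}$ $Q$-paths from $x$ to $y$ whose edges lie in the chosen digraphs.
\end{enumerate}

\subsection{Slots}

For each $i$ choose $\lfloor n/\ell\rfloor$ positions so that consecutive ones are at distance $\ell$, apart from one distance in $[\ell,2\ell)$. By considering a random rotation, we may assume that they include at most half of the positions of each role in $C_i$. The chosen positions at distance at least $\ell$ from $Z_i$ are the \emph{anchors} of $C_i$.

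Cut $C_i$ at its anchors and frozen positions. The resulting paths, other than the frozen edges, are the \emph{slots} of $C_i$. Their lengths lie in $[k,4\ell]$. Their interior positions are called \emph{inner}. A slot is \emph{standard} if it has length $\ell$ and both its ends are anchors. All but $O(n^{1-\theta})$ slots of $C_i$ are standard.

For $r\in\cR_g$ let $u_{i,r}n$ be the number of inner positions of role $r$ in $C_i$, so $u_{i,r}\ge n^{-\kappa}/3$. By the pigeonhole principle there are a type $Q_{i,r}$ and an index $0<s_{i,r}<\ell$ such that at least $n^{1-2\kappa}$ standard slots of $C_i$ have type $Q_{i,r}$, and position $s_{i,r}$ of such a slot has role $r$.

\subsection{Exchangers and kits}

We write $W(0),\dots,W(\ell)$ for the vertices of a path $W$ of length $\ell$. Let $Q$ be a type of length $\ell$, let $1\le s\le\ell/2$ and let $u\ne v$ be vertices. A \emph{$(Q,s)$-exchanger for $(u,v)$} is a sequence of disjoint $Q$-paths $W_{-k},\dots,W_k$ in $H'-v$ such that $W_0(s)=u$ and $H''$ contains edges between the following pairs:
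\begin{enumerate}[(E1)]
\item $W_{a-1}(s),W_a(s)$ for $0<a\le k$, and $W_k(s-1),v$;
\item $W_{a-1}(s),W_a(s+1)$ for $-k<a\le0$, and $v,W_{-k}(s+1)$;
\item $W_{a+1}(\ell-1),W_a(\ell)$ for all $a$, where $W_{k+1}:=W_{-k}$.
\end{enumerate}
These edges must be directed like the $s$th, the $(s+1)$th and the $\ell$th edge of $Q$ respectively. For $\ell/2<s<\ell$ we use the same definition with all paths read backwards.

Start at $W_a(0)$ and move forwards, taking one of these edges whenever possible. The edges in (E1) and (E2) lead us to $W_{a+1}(s+1)$, and (E3) leads us back to $W_a(\ell)$. This gives $2k+1$ new disjoint $Q$-paths with the same pairs of ends as before. The vertex $u$ is no longer used, $v$ appears at index $s$, and every other vertex keeps its index.

There are at least $n^{(2k+1)(\ell+1)-1-O(\kappa)}$ exchangers for any $Q,s,u,v$. Indeed, the edges in (E1) and the $s$th edges of $W_0,\dots,W_k$ form a path of length $2k+2$ from $u$ to $v$. So do the edges in (E2) and the $(s+1)$th edges of $W_0,\dots,W_{-k}$. The edges in (E3) and the last edges of all the $W_a$ form a cycle, which is a union of two paths of length $2k+1$. We choose these four paths by (H), taking the ends of the last two arbitrarily. Each $W_a$ then lacks a middle part of length at least $\ell/2-2\ge k$, which we choose by (H), and an initial part, which we choose greedily. The number of choices with a repeated vertex is negligible.

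A \emph{task} consists of a type $P$ of length $j\in[k,4\ell]$, distinct vertices $v_0,\dots,v_j$ and pairs $(Q_1,s_1),\dots,(Q_{j-1},s_{j-1})$. A \emph{kit} for this task is a sequence of $f:=(j-1)(2k+1)$ disjoint paths avoiding $v_0,\dots,v_j$ with the following property. For each $a$ the $a$th group of $2k+1$ paths is a $(Q_a,s_a)$-exchanger for some $(u_a,v_a)$, and $v_0u_1\dots u_{j-1}v_j$ is a $P$-path in $H''$. By (H) and the above count, every task has at least $\beta n^{(\ell+1)f}$ kits, where $\beta=n^{-O(\kappa)}$.

Call a sequence of $a\le f$ paths \emph{promising} for a task if it is the beginning of at least $2^{-a}\beta n^{(\ell+1)(f-a)}$ of its kits. The empty sequence is promising, and a promising sequence of length $f$ is a kit. Given a promising sequence of length $a<f$, at least $2^{-a-1}\beta n^{\ell+1}$ paths extend it to a promising sequence. We call the set of these paths a \emph{test set}. There are $n^{O(1)}$ test sets, and each consists of at least $n^{\ell+1-O(\kappa)}$ paths in $H'$ of a single type.

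\subsection{Random placements}

In (i), let $\phi_1,\dots,\phi_M$ be independent uniformly random placements extending $\psi_1,\dots,\psi_M$. In (ii), let $\phi_i:=\sigma\circ\pi_i$ for a uniformly random $\sigma$. Each $\phi_i$ is again uniform. A \emph{cell} is a pair $(i,v)$ such that $\phi_i^{-1}(v)$ is inner.

Let $I$ be a standard slot of $C_i$ of type $Q$, whose inner positions have roles $r_1,\dots,r_{\ell-1}$. A $Q$-path $W$ in $H'$ \emph{fits} $I$ if $W(0)$ and $W(\ell)$ are the images of the first and last position of $I$, and for each $0<j<\ell$ the position $\phi_i^{-1}(W(j))$ is inner and has role $r_j$.

We define a $2\ell$-uniform hypergraph $\cH$. Its vertices are the standard slots of all the cycles, the cells and the edges of $H'$. Whenever $W$ fits a slot $I$ of $C_i$, there is a hyperedge consisting of $I$, the $\ell-1$ cells $(i,W(j))$ and the $\ell$ edges of $W$. Its weight is
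\[n^2\mu_Q(W)\prod_{j=1}^{\ell-1}u_{i,r_j}^{-1}\le n^{1-\ell+O(\kappa)},\]
where $\mu_Q$ is given by Proposition~\ref{prop:mu} for $H'$. In particular:
\begin{enumerate}[(W)]
\item[(W)] The hyperedges with a given slot and $a$ given cells have total weight at most $n^{-a+O(\kappa)}$.
\end{enumerate}

\begin{prop}\label{prop:loads}
Very likely, all of the following hold.
\begin{enumerate}[\rm(a)]
\item Every standard slot and every cell has load $1\pm n^{-\theta/2}$.
\item Every edge of $H'$ has load at most $1+n^{-\theta/2}$, and every pair has load at most $n^{-1/2}$.
\item For all $i,r$ and every test set of type $Q_{i,r}$, the hyperedges whose slot lies in $C_i$ and whose path lies in this set have total weight at least $n^{1-O(\kappa)}$.
\item Every vertex is the image of an end of $O(n^{1-\theta})$ non-standard slots.
\end{enumerate}
\end{prop}

\begin{proof}
A $Q$-path $W$ avoiding $\psi_i(Z_i)$ fits a given standard slot of type $Q$ in $C_i$ with probability $(1\pm O(n^{-\theta}))n^{-2}\prod_ju_{i,r_j}$. So its expected contribution is $(1\pm O(n^{-\theta}))\mu_Q(W)$. By Proposition~\ref{prop:mu}, a sequence drawn from $\mu_Q$ fails to be such a path with probability $O(n^{-\theta})$. This remains true if we condition on one of its vertices, or on its two ends, being given distinct vertices outside $\psi_i(Z_i)$.

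For (a), condition first on the images of the ends of a slot. By Proposition~\ref{prop:mu}(i), its expected load is $1\pm O(n^{-\theta})$. Next, condition instead on $\phi_i^{-1}(v)$ being a given inner position of role $r$. Each inner position of role $r$ in a standard slot contributes $(1\pm O(n^{-\theta}))/(u_{i,r}n)$ to the expected load of $(i,v)$. So this expected load is $1\pm O(n^{\kappa-\theta})$. In both cases, exchanging two other values of $\phi_i$ affects only the at most four slots ending at these vertices and the paths through them. By (W), it changes the load by at most $n^{-1+O(\kappa)}$. Now (B2) gives (a).

In (c), the expected weight is at least $n^{1-O(\kappa)}$ by Proposition~\ref{prop:mu}(iii), and an exchange alters the weight by at most $n^{O(\kappa)}$. So (B2) applies again.

Let $e$ be an edge of $H'$. In each $C_i$, all but at most four slots can use $e$ only with both its ends as cells, and the others need at least one of its ends as a cell. So by (W) each cycle contributes at most $n^{-1+O(\kappa)}$ to the load of $e$. In (ii) this gives the required bound. In (i), the expected load is at most $(1+O(n^{-\theta}))M/d'$ by Proposition~\ref{prop:mu}(ii), and we apply (B1). It also follows, using (W), that a pair containing a slot or a cell has load at most $n^{-1+O(\kappa)}$. Two given edges prescribe at least two cells in any slot, and at least three in all but eight slots of each cycle. So their load is at most $Mn^{-2+O(\kappa)}$. This proves (b).

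Finally, (d) is trivial in (ii). In (i), each vertex is frozen in at most $n^{1-\theta}$ cycles, and in every other cycle it is an end of a non-standard slot with probability $O(n^{-\theta})$. So (B1) gives (d).
\end{proof}

In (i), a vertex outside $\psi_i(Z_i)$ has expected role $O(n^{-\theta})$ under $\phi_i$. So (B1) shows that very likely $|\ex(v)|=O(n^{-\theta}M)$ for all $v$. If $g\ne0$, it also shows that very likely the following holds for all distinct $v,v'$. There are at least $n^{-2\kappa}M/20$ indices $i$ for which $\phi_i$ puts $v$ at an inner position of role $1$ and $v'$ at an inner position of role $1-g$. Fix $\phi_1,\dots,\phi_M$ with all the properties above.

\subsection{Correcting the excess}

This step is needed only in (i) with $g\ne0$. While $\ex\ne b$, choose $v,v'$ with $\ex(v)>b(v)$ and $\ex(v')<b(v')$. Exchange them in one of the placements just described, and call the two cells \emph{moved}. This lowers $\ex(v)$ by $g$ and raises $\ex(v')$ by $g$. Since $\ex\equiv b\pmod g$, each vertex takes part in $O(n^{-\theta}M)$ exchanges.

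We always use a placement in which neither $v$ nor $v'$ has moved and fewer than $n^{1-\theta/2}$ exchanges have been made. This excludes only $O(n^{-\theta/2}M)$ placements. So we reach placements $\phi_i'$ with excess $b$. Where this step is not needed, we put $\phi_i':=\phi_i$. It remains to find a packing in which all vertices have the same roles as under the $\phi_i'$.

\subsection{Filling the slots}

Delete from $\cH$ all hyperedges containing a moved cell, and divide the weights by $1+n^{-\theta/2}$. All loads are now at most $1$. By (W), standard slots and unmoved cells have load at least $1-n^{-\theta/3}$, and Proposition~\ref{prop:loads}(c) still holds. Apply Proposition~\ref{prop:match} to the sets in Proposition~\ref{prop:loads}(c) and the following sets:
\begin{itemize}
\item for each $i$, the hyperedges whose slot lies in $C_i$;
\item for each $v$, the hyperedges whose path contains $v$ as an interior vertex;
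\item for each $v$, the hyperedges whose path ends at $v$, at either end.
\end{itemize}
Fill each slot covered by the matching with its path. The other slots, standard or not, are \emph{faulty}. In each cycle, assign the unused vertices to the inner positions of the faulty slots so that every vertex has the same role as under $\phi_i'$. This is possible since the paths already chosen respect these roles.

Let $\eps:=\min\{\theta/3,1/(2000\ell^2)\}$, so $\kappa\ll\eps$. By the choice of the matching and Proposition~\ref{prop:loads}(d), each cycle has $O(n^{1-\eps})$ faulty slots and each vertex lies in $O(n^{1-\eps})$ faulty slots altogether. Moreover, each test set of type $Q_{i,r}$ contains at least $n^{1-O(\kappa)}$ of the paths filling slots of $C_i$.

Consider a faulty slot of $C_i$ of type $P$, with vertices $v_0,\dots,v_j$. It defines a task, in which $(Q_a,s_a):=(Q_{i,r},s_{i,r})$ for the role $r$ of $v_a$. Building promising sequences one path at a time, we find at least $n^{f-O(\kappa)}$ kits for this task which consist of paths filling slots of $C_i$. Any such kit repairs the slot: we use its exchangers to replace each $u_a$ by $v_a$, and fill the slot with $v_0u_1\dots u_{j-1}v_j$. The result is again a placement. No vertex changes its role, no anchor or frozen position changes its image, and all new edges lie in $H''$.

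We repair the faulty slots one after another. Call a vertex \emph{busy} if it is incident with at least $n^{1-\eps/2}$ used edges of $H''$. There are $O(n^{2-\eps})$ repairs, so there are $O(n^{1-\eps/2})$ busy vertices. We choose a kit whose paths contain no busy vertex and belong to no earlier kit for $C_i$, and whose edges in $H''$ are unused. A busy vertex then gains edges only in repairs of faulty slots containing it. So every vertex is incident with $O(n^{1-\eps/2})$ used edges of $H''$.

Such a kit exists. Each vertex lies on at most two of the paths originally filling slots of $C_i$. Each edge of $H''$ needed by a kit joins one of its paths to another of its paths or to one of $v_0,\dots,v_j$. So our requirements exclude only $O(n^{f-\eps/2})$ of the $n^{f-O(\kappa)}$ kits. Once all slots are repaired, we have the required packing. This completes the proof of Lemma~\ref{lem:pack}.\qed

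\section{$C$ has few sinks or few transit vertices}\label{sec:rare}

Let $g\in\{0,2\}$, and call a position of $C$ \emph{rare} if its role lies outside $\cR_g$. So the rare positions are the sources and sinks if $g=0$, and the transit positions if $g=2$. Let $Z$ consist of the rare positions together with all maximal runs of fewer than $k$ other positions. Then $Z$ is $k$-spaced. The following lemma embeds many copies of $C[Z]$ with the correct excess modulo $g$. To prove it, we string these copies together into cycles in which no role is rare.

\begin{lemma}\label{lem:rare}
Suppose that $1/n\ll\theta,\eta,1/k$ and $\theta\le1/4$. Let $H$ be $(\eta,k)$-connected with all in- and outdegrees $d\pm n^{1-\theta}$, and let $Y\subseteq V$ have even size at most $n^{1-\theta}$. Suppose that $C$ has $z$ rare positions, where $1\le z\le n^{1-2\theta}$, and let $e$ be an integer with $\eta n/z\le e\le n$. If $g=2$ and $e$ is odd, suppose also that $Y=\emptyset$ and $ez\ge n$. Then there are partial placements $\psi_1,\dots,\psi_e:Z\to V\setminus Y$ such that:
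\begin{enumerate}[\rm(i)]
\item the frozen edges are mapped to distinct edges of $H$;
\item each vertex lies in $O(ez/n)$ of the sets $\psi_i(Z)$;
\item every family of extensions has excess congruent to $0$ modulo $g$.
\end{enumerate}
\end{lemma}

\begin{proof}
Each maximal run of non-rare positions is consistently oriented if $g=0$ and antidirected if $g=2$. So it can be shortened or lengthened by two positions without changing any other role. Shorten every run of more than $k+1$ such positions until it has $k$ or $k+1$. This gives a cycle $C_0$ which contains $C[Z]$, has the same rare positions and has length $L\le(k+2)z$, where $L\equiv n\pmod 2$.

Let $n':=n-|Y|$. For odd $j$ with $jL\le n/10$, cut $C_0$ open inside a shortened run, join $j$ copies of it cyclically, and lengthen one copy of this run to get a cycle $C(j)$ on $n'$ positions. It contains $j$ disjoint copies of $C[Z]$, and these contain all its rare positions.

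Let $M\in\{\lceil20eL/n\rceil+20,\lceil20eL/n\rceil+21\}$ have the same parity as $e$. Then $M=O(ez/n)$. Write $e=j_1+\dots+j_M$ with odd $j_i=e/M\pm2$, and let $C_i:=C(j_i)$. We have $j_iL\le n/10$ and $j_iz=\Omega(n)$. So each $C_i$ has $\Omega(n)$ positions of each of the three roles. Also, no $C_i$ contains more than a tenth of all $ez$ rare positions.

We now form disjoint pairs of rare positions. Suppose first that $g=0$. List the $T:=ez/2$ sources cycle by cycle, and likewise the $T$ sinks. Pair the $a$th source with the $(a+\lfloor T/2\rfloor)$th sink, with indices modulo $T$.

Suppose next that $g=2$. List the $T:=ez$ transit positions cycle by cycle. Put $w:=T/2$ if $e$ is even and $w:=(T-n)/2$ if $e$ is odd. This is a non-negative integer because $z\equiv n\pmod2$. For $a\le w$, pair the $a$th position with the $(a+\lfloor T/2\rfloor)$th. If $e$ is odd, exactly $n$ positions are unpaired, and we map them bijectively to $V$.

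In all cases the two positions of a pair lie in different cycles. For each pair in turn, map both positions to a vertex of $V\setminus Y$ not yet used by either cycle. Extend these maps to placements $\pi_i$ of the $C_i$ onto $V\setminus Y$. If $g=0$, each vertex is a source as often as it is a sink. If $g=2$, the number of times each vertex of $V$ is a transit vertex is congruent to $e$ modulo $2$.

These properties survive any permutation of $V\setminus Y$. So Lemma~\ref{lem:pack}(ii), applied to $H-Y$ with $\theta/2$ and $\eta/2$, gives edge-disjoint copies of $C_1,\dots,C_M$ which have them too. The $e$ copies of $C[Z]$ inside these cycles are as required.
\end{proof}

\section{Splitting the unused edges}\label{sec:reserve}

We next set aside a sparse digraph $R$ such that every digraph which is close to $R$ and has the right degrees splits into regular bipartite digraphs.

\begin{lemma}\label{lem:reserve}
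Suppose that $1/n\ll1/q\ll\gamma\ll\delta,\eta,1/k$ and $\delta\le1/10$. Let $G$ be $d$-regular and $(\eta,k)$-connected. Let $n^{1-\gamma}\le m\le qn^{1-\gamma}$, $N:=\lceil n^{3\gamma}\rceil$ and $\lambda:=2\lfloor n^{1-6\gamma}\rfloor$. Then there are digraphs $R_0\subseteq R\subseteq G$ and, for each $a\in[N]$, disjoint $m$-sets $S_a,T_a\subseteq V$ with the following properties. Here $s^+(v)$ and $s^-(v)$ count the indices $a$ with $v\in S_a$ and $v\in T_a$ respectively.
\begin{enumerate}[\rm(i)]
\item $s^+(v)+s^-(v)\le3Nm/n$ for all $v$.
\item For all $v$ and both signs, $d_R^\pm(v)$ is within $n^{2/3}$ of $\lambda s^\pm(v)$, and $d^\pm_{R_0}(v)$ is within $n^{2/3}$ of $2n^{1-2\delta}$.
\item Let $F$ be a digraph with $d_F^\pm(v)=\lambda s^\pm(v)$ for all $v$, such that $F\triangle R$ has maximum degree at most $n^{1-\delta}$. Then $F$ decomposes into $F_1,\dots,F_N$, where $F_a$ is a $\lambda$-regular bipartite graph with classes $S_a,T_a$, directed from $S_a$ to $T_a$.
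\end{enumerate}
\end{lemma}

\begin{proof}
Choose the pairs $(S_a,T_a)$ independently and uniformly at random. Say that $a$ is \emph{eligible} for $xy$ if $x\in S_a$ and $y\in T_a$. For $a\ne a'$ and $v\ne v'$, an \emph{$(a,a')$-route} from $v$ to $v'$ is a path $y_0x_1y_1\dots x_ky_k$ in $G$ with $y_0=v$ and $y_k=v'$, whose edges are $x_jy_{j-1}$ and $x_jy_j$, such that all $x_j$ lie in $S_a\cap S_{a'}$ and $y_1,\dots,y_{k-1}$ lie in $T_a\cap T_{a'}$. By Chernoff's bound and (B2), we can fix the sets so that (i) holds and:
\begin{itemize}
\item every ordered pair of distinct vertices has an eligible index;
\item every vertex has $dm/n\pm n^{0.55}$ outneighbours in each $T_a$ and inneighbours in each $S_a$;
\item every vertex has at least $n^{1-4\gamma}$ outneighbours in each $T_a\cap T_{a'}\cap T_{a''}$;
\item there are at least $n^{2k-1-O(\gamma)}$ $(a,a')$-routes from any vertex to any other.
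\end{itemize}

Let $p:=\lambda n/(dm)$, so $n^{-6\gamma}\le p\le1/N$. Independently give each edge of $G$ at most one label, taking each eligible index with probability $p$. Let $R$ consist of the labelled edges. Each edge is labelled with probability at least $p\ge2n^{1-2\delta}/d$. So we can choose a random $R_0\subseteq R$ which contains the edges of $G$ independently with probability $2n^{1-2\delta}/d$. A route is \emph{good} if its edges $x_jy_{j-1}$ have label $a$ and its edges $x_jy_j$ have label $a'$. By (B1) and (B3), we can fix an outcome in which (ii) holds and:
\begin{enumerate}[(R1)]
\item every vertex in $S_a\cup T_a$ is incident with $\lambda\pm n^{0.6}$ edges labelled $a$;
\item every vertex in $S_a$ sends at least $n^{1-O(\gamma)}$ edges labelled $a$ to each $T_{a'}$;
\item there are at least $n^{2k-1-O(\gamma)}$ good $(a,a')$-routes from any vertex of $T_a\cap T_{a'}$ to any other.
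\end{enumerate}

Let $F$ be as in (iii), and give each edge of $F-R$ any eligible label. For $v\in S_a$, let $e^+(v,a)$ be the number of edges of $F$ with tail $v$ and label $a$, minus $\lambda$. For $v\in T_a$, define $e^-(v,a)$ in the same way using heads. All other values are zero. Then $\sum_ae^\pm(v,a)=0$ and $\sum_a|e^\pm(v,a)|\le2n^{1-\delta}$. We will make all these numbers zero by changing labels to other eligible labels. Each edge is relabelled at most once.

While $e^+(v,a)>0>e^+(v,a')$ for some $v,a,a'$, take an edge of $F$ from $v$ to $T_{a'}$ with label $a$ and relabel it $a'$. This happens at most $n^{1-\delta}$ times for each $v$. By (R2) we can always use a head which has been used fewer than $n^{1-\delta/2}$ times. In the end $e^+=0$ and $\sum_a|e^-(v,a)|=O(n^{1-\delta/2})$. As $|S_a|=|T_a|$, we also have $\sum_ve^-(v,a)=0$ for each $a$.

At each $v$, pair the units of surplus in $e^-(v,\cdot)$ with the units of deficit. This gives $O(n^{1-\delta/2})$ \emph{tokens} $(v;a,a')$, each recording one edge too many with label $a$ and one too few with label $a'$. Exchanging the two labels along a good $(a,a')$-route from $v$ to $w\in T_a\cap T_{a'}$ replaces such a token by $(w;a,a')$. It has no other effect on $e^\pm$.

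Every index occurs first in as many tokens as it occurs second. So as long as tokens remain, there are two of the form $(v;a,a')$ and $(v';a',a'')$. Move both to a third vertex $w\in T_a\cap T_{a'}\cap T_{a''}$. There they merge into $(w;a,a'')$, or vanish if $a=a''$. After $O(n^{2-\delta/2})$ steps no token is left, and the label classes are the required $F_a$.

It remains to check that the routes can be found. Call a vertex busy if it is incident with at least $n^{1-\delta/4}$ relabelled edges. There are $O(n^{1-\delta/4})$ busy vertices. We choose $w$ and the interior vertices of our routes not to be busy. A busy vertex then gains only one further relabelled edge for each token it holds. So the relabelled edges and $R-F$ together have maximum degree $O(n^{1-\delta/4})$. Avoiding these edges and the busy vertices excludes only $O(n^{2k-1-\delta/4})$ of the routes in (R3).
\end{proof}

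\section{Finding the decomposition}\label{sec:main}

\subsection{Wires, switches and teams}

We use the classical rearrangeable network of Bene\v s \cite{Ben}.

\begin{prop}\label{prop:benes}
Every permutation of $[q]^D$ can be performed in $2D-1$ stages, where stage $j$ is a permutation which changes only coordinate $|D-j|+1$.
\end{prop}

\begin{proof}
Let $\pi$ be the permutation and suppose that $D\ge2$. Form a $q$-regular bipartite multigraph on two copies of $[q]^{D-1}$ by joining, for each $x$, the first $D-1$ coordinates of $x$ to those of $\pi(x)$. By K\"onig's theorem it has a proper edge colouring with colours in $[q]$. First change the last coordinate of each $x$ to its colour. Then apply induction within each colour, and finally correct the last coordinate.
\end{proof}

Suppose that we are given $q^D+q^{D-1}$ disjoint subpaths of $C$, called \emph{wires}, which all have the same type. Each has \emph{marked} edges $e_0,e_1,e_1',\dots,e_{2D-1},e_{2D-1}'$ in this order. These begin with its first edge and end with its last, and there are exactly $k$ further positions between consecutive marked edges. We index $q^D$ \emph{main} wires by $[q]^D$ and call the others \emph{spare}. A \emph{block of stage $j$} is a set of $q$ main wires whose indices differ only in coordinate $|D-j|+1$. In each stage we give each block its own spare wire.

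An \emph{$r$-switch} is a complete bipartite graph with classes $\{x_w:w\in\Z_r\}$ and $\{y_w:w\in\Z_r\}$, with all edges directed from one class to the other. Take $r$ copies of $C$ and $r$ wires, both indexed by $\Z_r$, and a marked edge $e$. We \emph{install} the switch at $e$ as follows. In copy $i$, we map the first and second end of the edge $e$ of wire $w$ to $x_w$ and $y_{w+i}$ respectively, naming the classes so that the directions agree. Each edge of the switch is then used exactly once.

Let $\sigma$ be a permutation of $\Z_r$. We \emph{set the switch to $\sigma$} by letting copy $i$ use instead the edges between $x_w$ and $y_{\sigma(w)+i}$, for all $w$. Each edge is still used exactly once. In each of the $r$ copies, the path which enters the switch on wire $w$ now leaves it on wire $\sigma(w)$.

A \emph{team} consists of $q+1$ copies of $C$, namely one \emph{leader} and $q$ \emph{helpers}, together with vertex-disjoint switches installed as follows. For each block of each stage $j$ there are:
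\begin{itemize}
\item a $(q+1)$-switch at $e_j$, on the block and its spare wire, for all $q+1$ copies;
\item a $q$-switch at $e_j'$, on the block, for the $q$ helpers.
\end{itemize}
The edges $e_0$ of the main wires of the leader are its \emph{holes}.

\begin{prop}\label{prop:team}
Suppose that the copies in a team have placements which agree with its switches and map all edges other than the holes to distinct edges of $G$. Let $E$ be the set of these edges. Let $S$ and $T$ be the sets of images of the tails and of the heads of the holes. If $E'\subseteq E(G)\setminus E$ is any perfect matching from $S$ to $T$, then $E\cup E'$ decomposes into $q+1$ copies of $C$.
\end{prop}

\begin{proof}
Give $E'$ to the leader. The path starting on main wire $w$ then continues on wire $\pi(w)$, for some permutation $\pi$ of $[q]^D$. Apply Proposition~\ref{prop:benes} to $\pi^{-1}$. This prescribes a permutation $\sigma$ of each block of each stage. Set the $(q+1)$-switch of this block to $\sigma$, fixing the spare wire, and set its $q$-switch to $\sigma^{-1}$.

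In a helper the two switches cancel, and in the leader the switches undo $\pi$. So in every copy the path starting at the first vertex of a wire ends at the last vertex of the same wire. These paths are disjoint and cover the same vertices as the wires did. They all have the common type of the wires. Hence each of the $q+1$ resulting digraphs is a copy of $C$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

We saw in the introduction that the condition is necessary. So suppose that $d$ is even or $t(C)d\ge n$. By Proposition~\ref{prop:conn}, $G$ is $(\eta,k)$-connected for some constants $\eta$ and $k$.

\medskip\noindent\textbf{Step 1:} \emph{Choosing the constants.}

For $\theta\le1/4$, let $\kappa(\theta)\le\theta/4$ be a value of $\kappa$ for which Lemma~\ref{lem:pack} holds with $\eta/2$ and $k$. For $c\le1/10$, let $\gamma(c)\le c/100$ be such that Lemma~\ref{lem:reserve} applies with $\delta=\kappa(c/2)/2$ to all constants $\gamma\le\gamma(c)$. Put
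\[\kappa_0:=\min\{\kappa(1/20),\ \kappa(\gamma(1/10)/3)\}.\]

If $C$ has at least $n^{1-\kappa_0}$ positions of each role, let $g:=1$, $c:=1/10$, $\gamma:=\gamma(c)$, $z:=0$ and $Z:=\emptyset$.

Otherwise let $g:=0$ if $C$ has fewer than $n^{1-\kappa_0}$ sinks, and $g:=2$ if it has fewer than $n^{1-\kappa_0}$ transit positions. Define $z$ and $Z$ as in Section~\ref{sec:rare} and let $c:=\kappa_0/3$. Let $\gamma:=\gamma(c)$ if $z\le n^{\gamma(c)/2}$, and $\gamma:=\gamma(c)/14$ otherwise.

In all cases $z\le|Z|\le n^{1-2c}$, and either $z\le n^{\gamma/2}$ or $z>n^{7\gamma}$. Moreover, $C$ has enough positions of each role in $\cR_g$ for Lemma~\ref{lem:pack} to apply with $\theta=\gamma/3$ and with $\theta=c/2$.

Let $\kappa:=\kappa(c/2)$ and $\delta:=\kappa/2$, and choose an integer $q$ with $1/q\ll\gamma$. There are only three possibilities for $(c,\gamma)$, so $n_0$ does not depend on $C$. Let $m=q^D$ satisfy $n^{1-\gamma}\le m<qn^{1-\gamma}$. Apply Lemma~\ref{lem:reserve} to obtain $N$, $\lambda$, $R_0$, $R$ and the sets $S_a,T_a$.

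Among the $d$ copies of $C$ to be embedded, set aside $\lambda$ teams for each $a\in[N]$. These contain $M:=(q+1)N\lambda$ copies, where $n^{1-3\gamma}\le M\le n^{1-2\gamma}$.

\medskip\noindent\textbf{Step 2:} \emph{Placing the rare positions.}

We choose partial placements with domain $Z$ for all $d$ copies, such that:
\begin{itemize}
\item the frozen edges are mapped to distinct edges of $G-R$;
\item each vertex is used $O(z)$ times;
\item all families of extensions have excess congruent to $0$ modulo $g$;
\item the leaders of the teams for $a$ avoid $S_a\cup T_a$.
\end{itemize}
If $z=0$ there is nothing to choose. The third property holds in this case because $g=2$ would imply that $t(C)=0$, and so that $d$ is even.

If $1\le z\le n^{\gamma/2}$, apply Lemma~\ref{lem:rare} to $G-R$ with $\theta=\gamma/2$, $e=d$ and $Y=\emptyset$. This is where we use that $t(C)d\ge n$ when $d$ is odd. Only $O(mz)=o(n)$ of the resulting partial placements meet a given $S_a\cup T_a$, and there are $o(n)$ leaders. So we can assign suitable ones to the leaders greedily.

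If $z>n^{7\gamma}$, apply Lemma~\ref{lem:rare} with $\theta=\gamma/2$ once for each $a$, taking $e=\lambda$ and $Y=S_a\cup T_a$. Note that $\lambda$ is even and $\lambda z\ge n$. Then apply it once more with $e=d-N\lambda$ and $Y=\emptyset$. Each time we first delete $R$ and the edges used so far. The latter have maximum degree $O(z)$.

\medskip\noindent\textbf{Step 3:} \emph{Installing the switches.}

A wire has $L\le4D(k+2)$ positions. Since $D\le\log_qn$, the choice of $q$ gives $2^L\le n^{\gamma/2}$. Take $\lfloor n/(L+2k)\rfloor$ disjoint segments of $C$ with $L+2k$ positions each, and discard those which meet $Z$. The middle $L$ positions of at least $2m$ of the remaining segments form paths of the same type. We choose our wires among these paths.

We choose the switches of all teams one at a time, using edges of $G-R$ not used before. A switch of a team for $a$ must avoid $S_a\cup T_a$, all vertices already used by this team, and all vertices lying in switches of $n^{-\gamma/2}N\lambda$ teams. Each team has $O(mD)$ switch vertices, so this excludes $o(n)$ vertices. The unavailable edges have maximum degree $o(n)$. Hence $\Omega(n^2)$ edges remain, and the K\H ov\'ari--S\'os--Tur\'an theorem provides the switch.

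Install the switches. In each leader for $a$, map the tails of the holes bijectively to $S_a$ and their heads bijectively to $T_a$. Each of the $M$ team copies now has a partial placement whose domain is $k$-spaced and has size at most $n^{1-\gamma/3}$. By Lemma~\ref{lem:reserve}(i) and our choices, no vertex is used by more than $n^{-\gamma/3}M$ of them.

\medskip\noindent\textbf{Step 4:} \emph{Embedding the teams.}

Obtain $H_1$ from $G-R$ by deleting the edges used in Steps 2 and 3. It is $(\eta/2,k)$-connected and has all in- and outdegrees $d\pm n^{1-\gamma/3}$.

Choose $b:V\to\Z$ with sum zero which is congruent modulo $g$ to the excess of a family of extensions of the team copies. If $g=1$, take $b=0$. If $g=2$, an even number of vertices have odd excess, so we can take $|b|\le1$. If $g=0$, then $b$ is determined and $|b|=O(z)$. In each case $|b|\le n^{1-c}\le n^{-\gamma/3}M$. So Lemma~\ref{lem:pack}(i) with $\theta=\gamma/3$ gives a packing of the team copies in $H_1$ with excess $b$.

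\medskip\noindent\textbf{Step 5:} \emph{Embedding the other copies.}

Let $H_2$ consist of $R_0$ and the edges of $H_1$ not used in Step 4. A vertex $v$ is the tail of $\lambda s^+(v)$ holes. So by \eqref{eq:excess} the teams use $M+b(v)-\lambda s^+(v)$ edges of $G$ with tail $v$. The other copies have so far used $O(z)$ such edges. By Lemma~\ref{lem:reserve}(ii),
\begin{align*}
d^+_{H_2}(v)&=d-d_R^+(v)+d_{R_0}^+(v)-\big(M+b(v)-\lambda s^+(v)\big)-O(z)\\
&=d-M+2n^{1-\kappa}\pm n^{1-c/2}.
\end{align*}
The same holds for indegrees, and $H_2$ is $(\eta/2,k)$-connected. By Step 2, the extensions of the other $d-M$ partial placements have excess congruent to $-b$ modulo $g$. So Lemma~\ref{lem:pack}(i) with $\theta=c/2$ gives a packing of them in $H_2$ with excess $-b$.

\medskip\noindent\textbf{Step 6:} \emph{Filling the holes.}

We now have $d$ placements of $C$ with excess zero, which map all edges other than the holes to distinct edges of $G$. Let $F$ consist of the unused edges of $G$. By \eqref{eq:excess}, $d_F^\pm(v)=\lambda s^\pm(v)$ for all $v$. As $F$ contains $R-R_0$, Lemma~\ref{lem:reserve}(ii) shows that $F\triangle R$ has maximum degree $O(n^{1-\kappa})\le n^{1-\delta}$.

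So Lemma~\ref{lem:reserve}(iii) splits $F$ into $\lambda$-regular bipartite graphs $F_a$ directed from $S_a$ to $T_a$. By K\"onig's theorem each $F_a$ is a union of $\lambda$ perfect matchings, and we give one of them to each team for $a$. By Proposition~\ref{prop:team}, the edges of each team together with its matching decompose into $q+1$ copies of $C$. Along with the copies from Step 5, these form a decomposition of $G$.\qed

\end{document}
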